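\documentclass[a4paper]{amsart}

\usepackage[breaklinks,colorlinks]{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*), font=\normalfont}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{clm}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\Cay}{Cay}

\title[Return sets need not contain a subgroup of finite index]{Return sets of minimal flows of $\bF_p^\omega$ need not contain a subgroup of finite index}
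\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$, we construct a subset of the countable vector space $\bF_p^\omega$ that meets every subgroup of finite index and whose Cayley graph has chromatic number at most $4p^4$. Thus Katznelson's question on recurrence has a negative answer over every finite field, and every infinite abelian group of bounded exponent has a syndetic subset $A$ such that $A-A$ contains no subgroup of finite index.
\end{abstract}

\maketitle

\section{Introduction}

The Bohr compactification of an abelian group $G$ is the largest equicontinuous factor of its \emph{universal minimal flow} $M(G)$, and an old problem in topological dynamics is to determine how much of $M(G)$ can be seen in this factor (definitions are collected at the end of the introduction). If $G$ is Polish and $M(G)$ is metrizable, nothing is lost: Ben Yaacov, Melleray, and Tsankov \cite[Corollary~3.4]{BMT} proved that $M(G)$ is then a compact group. As they point out, this settles, for groups with metrizable $M(G)$, the question of Glasner~\cite{Glasner} whether a monothetic Polish group without non-trivial continuous characters must be extremely amenable.

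Without metrizability, $M(G)$ can be much larger than the Bohr compactification, and the natural substitute for their theorem is a statement about recurrence. Let $G$ be a discrete abelian group and let $U$ be a non-empty open subset of a minimal $G$-flow. Is the \emph{return set}
\[
  N(U) = \{g \in G : g \cdot U \cap U \neq \emptyset\}
\]
always a Bohr neighbourhood of $0$? This problem goes back to F{\o}lner~\cite{Folner} and Veech~\cite{Veech} and is known as \emph{Katznelson's question}, after \cite{Katznelson}, where it is posed for the integers in terms of chromatic numbers. A positive answer for $G$ would imply that every group topology on $G$ without non-trivial continuous characters is extremely amenable (see \cite{Glasner} and \cite{Pestov}).

There is a good deal of evidence in favour of a positive answer. The set $N(U)$ contains a Bohr neighbourhood of $0$ up to a set of density zero \cite{Folner, Veech}. For the integers, no exceptional set is needed for nilsystems and their proximal extensions (Host--Kra--Maass~\cite{HKM}) or for certain skew products (Glasscock--Koutsogiannis--Richter~\cite{GKR}). The question takes its simplest form for the vector space $\bF_p^\omega$ of countably infinite dimension over the field with $p$ elements, a case studied by Griesmer~\cite{Griesmer}. There, Diophantine approximation plays no role, and a Bohr neighbourhood of $0$ is just a set that contains a subgroup of finite index. We show that for these groups the answer is negative.

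\begin{thm}
  \label{t:main1}
  For every prime $p$, there exist a metrizable minimal $\bF_p^\omega$-flow $X$ and a non-empty clopen set $U \sub X$ such that $N(U)$ contains no subgroup of finite index. Moreover, $X$ can be taken to be a finite-to-one extension of a rotation on a compact group.
\end{thm}

This is a consequence of the following statement about finite vector spaces, which is our main result. The point is that the number of colours does not depend on $k$.

\begin{thm}
  \label{t:main2}
  For every prime $p$ and every $k \geq 1$, there exist a finite vector space $W$ over $\bF_p$ and a set $D \sub W$ such that $D$ meets every subspace of codimension at most $k$ and $\Cay(W, D)$ has a proper colouring with $4p^4$ colours.
\end{thm}

For example, for every $k$, some $\bF_2^n$ can be partitioned into $64$ sets $A_i$ so that $\bigcup_i (A_i + A_i)$ contains no subspace of codimension $k$.

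The closest earlier construction is that of K\v{r}\'{\i}\v{z}~\cite{Kriz}, who separated topological recurrence from measurable recurrence using the Hamming ball of radius $k$ around $(1, \ldots, 1)$. This ball meets every subspace of codimension $k$, and a majority vote properly colours most of its Cayley graph. However, by Lov\'asz's theorem on Kneser graphs \cite{Lovasz}, the part that is left over requires a number of colours that grows with $k$. We use many such balls, of rapidly increasing dimensions, and let the place where each vote fails depend at random on the preceding ones. This has the effect that, after a bounded number of colours has been spent, only one ball remains to be dealt with at any given point, and a single linear functional takes care of that. We also mention that the analogue of Katznelson's question for double recurrence in the integers was answered in the negative by Alweiss~\cite{Alweiss}, by a different method.

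We do not treat the group of integers here, and we do not settle Glasner's question. A counterexample to the latter would give a set with finite chromatic number that meets every \emph{translate} of a Bohr neighbourhood. This suggests the following problem.

\begin{qst}
  Can the set $D$ in Theorem~\ref{t:main2} be chosen to meet every affine subspace of codimension at most $k$, with a number of colours that still depends only on $p$?
\end{qst}

Here are the definitions that we need. A \emph{$G$-flow} is a compact Hausdorff space on which $G$ acts continuously; it is \emph{minimal} if it has no proper non-empty closed invariant subset, and $M(G)$ is the minimal flow of which all the others are factors. The group is \emph{extremely amenable} if $M(G)$ is a point. Let $G$ be discrete and abelian. A \emph{Bohr neighbourhood of $0$} is a set that contains the preimage of a neighbourhood of $0$ under a homomorphism from $G$ to a finite-dimensional torus, and a set is \emph{syndetic} if finitely many of its translates cover $G$. For $S \sub G$, the \emph{Cayley graph} $\Cay(G, S)$ has vertex set $G$ and edges $\{x, x+s\}$ for $x \in G$, $s \in S$. A colouring of a graph is \emph{proper} if the two ends of each edge have different colours.

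In the next section, we prove a general colouring theorem for subgraphs of Cayley graphs that have slow local growth. We then carry out the construction and derive some corollaries. Apart from elementary probability, the only result used in the proofs is the Lov\'asz local lemma. Throughout, $p$ is a fixed prime, vector spaces are over $\bF_p$, and logarithms are natural.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Colouring thin subgraphs of a Cayley graph}

Let $V$ be a finite vector space and let $S \sub V$. For $v \in V$, denote by $\|v\|$ the least size of a subset of $S$ whose span contains $v$ (or $\infty$ if there is none), and put
\[
  B(x, R) = \{y \in V : \|y - x\| \leq R\}.
\]
All subgraphs of $\Cay(V, S)$ that we consider have vertex set $V$.

\begin{dfn}
  The set $S$ is \emph{$R$-independent} if each of its subsets of size at most $R$ is linearly independent. A subgraph $\Gamma$ of $\Cay(V, S)$ is \emph{$(R, M)$-thin} if for every $x \in V$, at most $M$ vertices can be reached from $x$ by a path of $\Gamma$ that stays inside $B(x, R)$.
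\end{dfn}

The connected components of a thin subgraph may be very large, and the next theorem makes no assumption about them.

\begin{thm}
  \label{t:thin}
  Let $M \geq 3$ and $R \geq 2000 (\log M)^2$. If $S$ is $R$-independent, then every $(R, M)$-thin subgraph of $\Cay(V, S)$ has a proper colouring with $p^2$ colours.
\end{thm}

The plan is to divide the edges between two graphs whose components have small diameter, making an independent choice for each direction $s \in S$. This is in the spirit of the $4$-colourings of $\bZ^d$, for all $d$, of Gao--Jackson~\cite{GaoJackson} and Holroyd--Schramm--Wilson~\cite{HSW}. We need two lemmas. The first is the local lemma of Erd\H{o}s and Lov\'asz, in its usual symmetric form (see \cite[Chapter~5]{AlonSpencer}).

\begin{lem}
  \label{l:local}
  Consider finitely many events, each of probability at most $1/(eM)$. Suppose that each of them is independent of the family formed by all the others, with at most $M-1$ exceptions. Then with positive probability, none of them occurs.
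\end{lem}

The second is a local version of the random partitions of Miller, Peng, and Xu~\cite{MPX}.

\begin{lem}
  \label{l:partition}
  Let $d$ be a metric on a finite set $V$, possibly taking the value $\infty$. Let $t \geq \log M + 4$, and suppose that all closed balls of radius $t+1$ have at most $M$ points. Then there exist independent random variables $(\omega_z)_{z \in V}$ and a random function $\theta \colon V \to \{0, 1\}$ such that for every $a \in V$:
  \begin{enumerate}
  \item the restriction of $\theta$ to $\{x : d(a, x) \leq 1\}$ is determined by the $\omega_z$ with $d(a, z) \leq t+1$;
  \item for each $i \in \{0, 1\}$, this restriction is identically equal to $i$ with probability at least $1/24$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $\omega_z = (\xi_z, b_z)$, where $\xi_z$ is exponential with mean $1$ and $b_z$ is an independent uniform bit. Put $\theta(x) = b_z$, where $z$ is the almost surely unique point that maximizes $\xi_z - d(x, z)$ subject to $d(x, z) \leq t$. Then (i) is clear.

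  For (ii), let $z$ range over the ball of radius $t+1$ around $a$. Put $\eta_z = \xi_z - d(a, z)$ and $\mu_z = \max_{z' \neq z} \eta_{z'}$, with $\max \emptyset = -\infty$. As $\xi_z$ is exponential and independent of $\mu_z$, we have $\bP(\eta_z > \mu_z + 2) \geq e^{-2} \bP(\eta_z > \mu_z)$. Summing over $z$, we see that with probability at least $e^{-2}$, some $z^*$ satisfies $\eta_{z^*} > \mu_{z^*} + 2$. The probability that $\xi_z > t-1$ for some $z$ is at most $M e^{1-t} \leq e^{-3}$. So with probability at least $e^{-2} - e^{-3} > 1/12$, the point $z^*$ exists and all $\xi_z$ are at most $t-1$.

  In that case, $\eta_{z^*} \geq \eta_a \geq 0$ gives $d(a, z^*) \leq t-1$. If $d(a, x) \leq 1$, then $d(x, z^*) \leq t$, and $\xi_z - d(x, z)$ differs from $\eta_z$ by at most $1$ for every $z$. Hence $\theta(x) = b_{z^*}$. Since the bits are independent of the $\xi_z$, this proves (ii).
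\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:thin}]
  Let $\Gamma$ be an $(R, M)$-thin subgraph, and set
  \[
    t = \lceil \log M \rceil + 4, \qquad \rho = \lceil 24 \log (2eM^2) \rceil.
  \]
  Then $2t + 3 \leq 15 \log M$ and $\rho \leq 90 \log M$, so $(2t+3)\rho \leq R$. In particular, $S$ is $(2\rho+1)$-independent. It follows that for $a \in V$, every $x \in B(a, \rho)$ can be written uniquely as $a + \sum_{s \in S} \alpha_s s$ with at most $\rho$ non-zero coefficients; we call the $\alpha_s$ the \emph{coordinates} of $x$ at $a$. It also follows that every edge is of the form $\{x, x+s\}$ for a unique $s \in S$, its \emph{direction}, and that along an edge inside $B(a, \rho)$ with direction $s$, the coordinate $\alpha_s$ changes by $\pm 1$ and the other coordinates do not change.

  Let $C(a)$ be the set of vertices that can be reached from $a$ by a path of $\Gamma$ inside $B(a, \rho)$. Let $d$ be the path metric of the auxiliary graph in which each $a$ is joined to all other points of $C(a)$. If $d(a, x) \leq n$, then $\Gamma$ contains a path from $a$ to $x$ inside $B(a, (n+1)\rho)$. By thinness, $d$-balls of radius $2t+2$ therefore have at most $M$ points.

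  Take independent copies $(\theta_s)_{s \in S}$ of the random function given by Lemma~\ref{l:partition} for $d$. For $a \in V$, let $E_a$ be the following event: there exist $i \in \{0, 1\}$ and $y \in C(a)$ with $\|y - a\| = \rho$ such that, for each of the $\rho$ directions $s$ in which $y$ has a non-zero coordinate at $a$, the function $\theta_s$ takes the value $i$ somewhere on $C(a)$. There are at most $2M$ choices for $(i, y)$, so
  \[
    \bP(E_a) \leq 2M (23/24)^\rho \leq 2M e^{-\rho/24} \leq 1/(eM).
  \]
  Moreover, $E_a$ is independent of the family of all $E_{a'}$ with $d(a, a') > 2t+2$. By Lemma~\ref{l:local}, we can fix the functions $\theta_s$ so that no $E_a$ occurs.

  For each edge of $\Gamma$, choose one of its ends $x$ and give the edge the label $\theta_s(x)$, where $s$ is its direction. Let $\Gamma_i$ be the graph formed by the edges with label $i$. We claim that the component of any $a$ in $\Gamma_i$ is contained in $B(a, \rho-1)$. If not, follow a path of $\Gamma_i$ from $a$ up to the first vertex $y$ with $\|y - a\| = \rho$. This path lies in $C(a)$, and it contains an edge in every direction in which $y$ has a non-zero coordinate. Thus $E_a$ occurs, a contradiction.

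  Now choose a base point in each component of $\Gamma_i$ and colour every vertex by the sum of its coordinates at the base point of its component. This is a proper colouring of $\Gamma_i$ with values in $\bF_p$. The two colourings together give a proper colouring of $\Gamma$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of the main result}

Fix $k \geq 1$. Call a subset of a vector space $V$ \emph{$k$-recurrent} if it meets every subspace of codimension at most $k$, that is, the kernel of every linear map $V \to \bF_p^k$. Note that a $k$-recurrent subset of a subspace of $V$ is $k$-recurrent in $V$.

We start with the linear analogue of the theorem of Erd\H{o}s~\cite{Erdos} on graphs with large girth and large chromatic number; the argument is the standard one.

\begin{lem}
  \label{l:girth}
  For every sufficiently large integer $T$, there exists a $k$-recurrent, $T$-independent set $Q \sub \bF_p^{T^2}$ with $|Q| \leq T^3$.
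\end{lem}
\begin{proof}
  Choose $T^3$ vectors independently and uniformly. The probability that they all avoid the kernel of some linear map to $\bF_p^k$ is at most $p^{kT^2}(1 - p^{-k})^{T^3}$. The probability that they satisfy a non-trivial linear relation with at most $T$ terms is at most $(pT^3)^T p^{-T^2}$. Both bounds tend to $0$ as $T \to \infty$.
\end{proof}

Combining such a set with the Hamming ball of \cite{Kriz}, we obtain our building blocks. They are $k$-recurrent, have no short relations, and can be coloured properly away from a very small set. Put $C = 5k+4$.

\begin{lem}
  \label{l:block}
  For every sufficiently large integer $T$, there exist a vector space $V$, subsets $S, Z \sub V$, and a function $\sigma \colon V \to \bF_p$ such that:
  \begin{enumerate}
  \item \label{i:size} $\dim V \leq T^C$ and $|S| \leq T^C$;
  \item \label{i:rec} $S$ is $k$-recurrent and $T$-independent;
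  \item \label{i:sign} $\sigma(x + s) = \sigma(x) + 1$ for all $x \in V \smallsetminus Z$ and $s \in S$;
  \item \label{i:small} $|Z + B(0, T)| \leq |V|/T$, where the ball is taken with respect to $S$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $N = T^5$ and $Y = \bF_p^N$, and let $H \sub Y$ be the set of vectors that differ from $\one = (1, \ldots, 1)$ in at most $k$ places. Then $|H| \leq (pN)^k$. The set $H$ is $k$-recurrent: the image of a linear map $\pi \colon Y \to \bF_p^k$ is spanned by the images of at most $k$ standard basis vectors, so we can change the corresponding entries of $\one$ to obtain an element of $\ker \pi$.

  Let $Q$ be given by Lemma~\ref{l:girth}. For each $h \in H$, take a copy $U_h$ of $\bF_p^{T^2}$ and the corresponding copy $Q_h \sub U_h$ of $Q$. Define
  \[
    V = Y \oplus \bigoplus_{h \in H} U_h, \qquad S = \{h + q : h \in H,\ q \in Q_h\}.
  \]
  Then \ref{i:size} holds for large $T$. The set $S$ is $T$-independent, because it projects bijectively onto the $T$-independent set $\bigcup_h Q_h$. Given a linear map $\pi \colon V \to \bF_p^k$, we can choose $h \in H \cap \ker \pi$ and then $q \in Q_h \cap \ker \pi$. This proves \ref{i:rec}.

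  For $x \in V$ and $a \in \bF_p$, let $n_a(x)$ be the number of entries of the $Y$-component of $x$ that are equal to $a$. Let $\sigma(x)$ be a value of $a$ for which $n_a(x)$ is largest. Put
  \[
    Z(t) = \{x \in V : |n_a(x) - n_b(x)| \leq t \text{ for some } a \neq b\}
  \]
  and $Z = Z(2k)$. Adding $\one$ permutes the numbers $n_a$ cyclically, and changing $k$ entries changes each difference $n_a - n_b$ by at most $2k$. This gives \ref{i:sign}.

  The $Y$-component of an element of $B(0, T)$ differs from a multiple of $\one$ in at most $kT$ places, so $Z + B(0, T) \sub Z(2k(T+1))$. For uniformly random $x$ and $a \neq b$, the difference $n_a(x) - n_b(x)$ is the position of a simple (or lazy simple) random walk after $N$ steps, and it takes any given value with probability $O_p(N^{-1/2})$. Hence $Z(2k(T+1))$ has density $O_{p,k}(T^{-3/2})$, which gives \ref{i:small} for large $T$.
\end{proof}

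The heart of the proof is the following proposition. It produces any number of $k$-recurrent sets and a colouring, with a fixed number of colours, whose monochromatic edges at any given point all come from the same set.

\begin{prp}
  \label{p:separate}
  For every $m \geq 1$, there exist a finite vector space $V$, $k$-recurrent sets $S_1, \ldots, S_m \sub V$, a colouring $c$ of $V$ with $4p^3$ colours, and a function $\lambda \colon V \to \{1, \ldots, m\}$ such that for all $j$, all $s \in S_j$, and all $x \in V$,
  \[
    c(x + s) = c(x) \quad \Longrightarrow \quad \lambda(x) = \lambda(x + s) = j.
  \]
\end{prp}
\begin{proof}
  Let $R$ be an integer which is large in terms of $p$, $k$, and $m$. Put $T_1 = R$ and $T_{j+1} = T_j^{5C}$, and for $1 \leq j \leq m$, let $(V_j, S_j, Z_j, \sigma_j)$ be given by Lemma~\ref{l:block} for $T_j$. Define
  \[
    V = V_1 \oplus \cdots \oplus V_m, \qquad S = S_1 \cup \cdots \cup S_m.
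  \]
  Then $S$ is $R$-independent and $\|x\| = \sum_j \|x_j\|$, where $\|x_j\|$ is computed with respect to $S_j$. The degree of $\Cay(V_j, S_j)$ is at most $\Delta_j = 2T_j^C$, and as $R$ is large,
  \begin{equation}
    \label{e:growth}
    m \Delta_j^4 / T_{j+1} \leq 1/p \qquad \text{for } j < m.
  \end{equation}

  Suppose that we are given functions $f_{jl} \colon V_j \to V_l$ for $1 \leq j < l \leq m$; they need not be linear. For $x \in V$ and $j < l$, write
  \[
    j \to_x l \quad \text{if} \quad x_l + f_{jl}(x_j) \in Z_l.
  \]
  This relation depends only on $x_j$ and $x_l$. Let $\Gamma$ be the subgraph of $\Cay(V, S)$ defined as follows: an edge $\{x, x'\}$ with direction in $S_j$ belongs to $\Gamma$ if $j \to_x l$ or $j \to_{x'} l$ for some $l > j$.

  \begin{clm}
    The functions $f_{jl}$ can be chosen so that $\Gamma$ has a proper colouring $\gamma$ with $p^2$ colours.
  \end{clm}
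  \begin{proof}[Proof of claim]
    Choose all values $f_{jl}(u) \in V_l$ independently and uniformly. We use a counting argument for sparse random sets, of the kind found in \cite{Beck}. Let $Z_l^+ = Z_l + \{v \in V_l : \|v\| \leq R\}$; this set has density at most $1/T_l$ in $V_l$. For $j < m$ and $y = (y_{j+1}, \ldots, y_m) \in V_{j+1} \times \cdots \times V_m$, put
    \[
      P_j(y) = \{u \in V_j : y_l + f_{jl}(u) \in Z_l^+ \text{ for some } l > j\},
    \]
    and let $\Gamma_j(y)$ be the graph formed by the edges of $\Cay(V_j, S_j)$ that have an end in $P_j(y)$. For fixed $j$ and $y$, the events $u \in P_j(y)$, for $u \in V_j$, are independent and have probability at most $m/T_{j+1}$.

    Call a subset of $V_j$ \emph{linked} if it is connected in the graph that joins two points when their distance in $\Cay(V_j, S_j)$ is $1$ or $2$. This graph has degree at most $\Delta_j^2$, and a linked set of size $n$ is the range of a walk of length $2(n-1)$ in it. So there are at most $|V_j| \Delta_j^{4n}$ linked sets of size $n$. Take $n = \dim V + m$. By \eqref{e:growth}, the probability that $P_j(y)$ contains a linked set of size $n$ for some $j$ and some $y$ is at most
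    \[
      \sum_{j < m} |V| \big( m \Delta_j^4 / T_{j+1} \big)^n \leq m |V| p^{-n} = m p^{-m} < 1.
    \]
    Fix the $f_{jl}$ so that this does not happen. The points of $P_j(y)$ in a component of $\Gamma_j(y)$ form a linked set, so there are fewer than $n$ of them. Therefore every component of $\Gamma_j(y)$ has at most $n(\Delta_j + 1)$ vertices.

    Now fix $x \in V$ and consider a path of $\Gamma$ that starts at $x$ and stays in $B(x, R)$. None of its edges has direction in $S_m$. If one of them has direction in $S_j$ with $j < m$, then it has an end $z$ such that $z_l + f_{jl}(z_j) \in Z_l$ for some $l > j$. Since $\|x_l - z_l\| \leq R$, this implies that $z_j \in P_j(x_{j+1}, \ldots, x_m)$. Thus the projection of the path to $V_j$ stays in the component of $x_j$ in $\Gamma_j(x_{j+1}, \ldots, x_m)$. It follows that $\Gamma$ is $(R, M)$-thin for $M = (n(\Delta_m + 1))^m$.

    Finally, $M$ is bounded by a power of $R$ whose exponent depends only on $k$ and $m$. So $R \geq 2000 (\log M)^2$ for large $R$, and Theorem~\ref{t:thin} applies.
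  \end{proof}

  Fix $f_{jl}$ and $\gamma$ as in the claim. For $x \in V$, the \emph{chain of $x$ starting at $i$} is the increasing sequence of indices that begins with $i$, in which each term $j$ is followed by the least $l > j$ with $j \to_x l$, and that ends when there is no such $l$. Let $L(x)$ be the chain starting at $1$ and let $\lambda(x)$ be its last term. For $j \notin L(x)$, let $j^-$ be the largest term of $L(x)$ below $j$. Then
  \begin{equation}
    \label{e:good}
    x_j + f_{j^- j}(x_{j^-}) \notin Z_j.
  \end{equation}
  Define
  \[
    \sigma(x) = \sum_{j \notin L(x)} \sigma_j \big( x_j + f_{j^- j}(x_{j^-}) \big) \in \bF_p.
  \]

  We need one more function, to record what happens when the last term of the chain is skipped. For $i < j$, define an integer $h_x(i, j)$ by downward induction on $j$. If there is no $l > j$ with $i \to_x l$, put $h_x(i, j) = 0$. Otherwise, take the least such $l$, form the sequence consisting of $i$ followed by the chain of $x$ starting at $l$, let $i' < j'$ be its last two terms, and put
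  \[
    h_x(i, j) = 1 + h_x(i', j').
  \]
  Here $j' > j$, and either $i' = i$ or $i' > j$. So the definition makes sense and, by the same induction,
  \begin{equation}
    \label{e:depend}
    h_x(i, j) \text{ depends only on } x_i \text{ and } x_{j+1}, \ldots, x_m.
  \end{equation}
  Let $h(x) = h_x(i, j)$, where $i < j$ are the last two terms of $L(x)$; if $L(x)$ has only one term, let $h(x) = 0$. Our colouring is
  \[
    c(x) = \big( \gamma(x),\ \sigma(x),\ |L(x)| \bmod 2,\ h(x) \bmod 2 \big).
  \]

  Let $s \in S_j$ and $x' = x + s$, and suppose that $c(x) = c(x')$. Since $\gamma(x) = \gamma(x')$, the edge $\{x, x'\}$ is not in $\Gamma$. Hence, if $j$ occurs in $L(x)$ or in $L(x')$, it is the last term of that chain, and it is enough to show that $j$ occurs in both. The points $x$ and $x'$ differ only in the $j$-th component, so the relations $\to_x$ and $\to_{x'}$ agree on pairs that do not involve $j$. In particular, $L(x)$ and $L(x')$ have the same terms below $j$.

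  Suppose first that $j$ occurs in neither chain. Then $L(x) = L(x')$, and the sums defining $\sigma(x)$ and $\sigma(x')$ differ only in the term with index $j$. By \eqref{e:good} and Lemma~\ref{l:block}\,\ref{i:sign}, we obtain $\sigma(x') = \sigma(x) + 1$, a contradiction.

  Suppose next that $j$ occurs in exactly one of the chains. What follows is symmetric in $x$ and $x'$, so we may assume that it is $L(x)$. Then $j > 1$; let $i$ be the term preceding $j$ in $L(x)$. If there is no $l > j$ with $i \to_x l$, then $L(x')$ ends at $i$, so $|L(x)| = |L(x')| + 1$, a contradiction. Otherwise, let $l$, $i'$, $j'$ be as in the definition of $h_x(i, j)$. After $i$, the chain $L(x')$ continues with $l$ and then follows the chain of $x$ starting at $l$, so its last two terms are $i'$ and $j'$. As $i' \neq j$ and $j' > j$, \eqref{e:depend} gives
  \[
    h(x') = h_{x'}(i', j') = h_x(i', j') = h(x) - 1,
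  \]
  which is again a contradiction.
\end{proof}

Both theorems of the introduction now follow quickly.

\begin{proof}[Proof of Theorem~\ref{t:main2}]
  Apply Proposition~\ref{p:separate} with $m = k+1$, and put
  \[
    W = V \oplus \bF_p^m, \qquad D = \bigcup_{j=1}^m \{(s, a) : s \in S_j,\ a \in \bF_p^m,\ a_j \neq 0\}.
  \]
  Let $\pi \colon W \to \bF_p^k$ be linear. As $m > k$, there is a non-zero $a \in \bF_p^m$ with $\pi(0, a) = 0$. Choose $j$ with $a_j \neq 0$, and then $s \in S_j$ with $\pi(s, 0) = 0$. Then $(s, a) \in D \cap \ker \pi$, so $D$ is $k$-recurrent.

  Give $(x, b) \in W$ the colour $(c(x), b_{\lambda(x)})$; this uses at most $4p^4$ colours. Let $s \in S_j$ and $a_j \neq 0$. If $c(x + s) = c(x)$, then $\lambda(x) = \lambda(x + s) = j$, and the second entries of the colours of $(x, b)$ and $(x + s, b + a)$ are $b_j$ and $b_j + a_j$. These are different, so the colouring is proper.
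\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main1}]
  Let $r = 4p^4$. For every $k \geq 1$, let $W_k$ and $D_k$ be given by Theorem~\ref{t:main2} and let $c_k \colon W_k \to \bZ/r\bZ$ be a proper colouring of $\Cay(W_k, D_k)$. Identify $\bF_p^\omega$ with $G = \bigoplus_k W_k$, a dense subgroup of the compact group $K = \prod_k W_k$. The formula
  \[
    g \cdot (x, t) = \Big( x + g,\ t + \sum_k \big( c_k(x_k + g_k) - c_k(x_k) \big) \Big),
  \]
  in which the sum is finite, defines an action of $G$ on $K \times \bZ/r\bZ$ by homeomorphisms. Let $X$ be a minimal subflow. It projects onto $K$, with fibres of size at most $r$. Choose $t$ such that $U = X \cap (K \times \{t\})$ is non-empty. An element of $D_k$ changes the second coordinate of every point, so $N(U)$ is disjoint from all the $D_k$. On the other hand, a subgroup of index at most $p^k$ in $G$ meets $D_k$.
\end{proof}

We finish with some consequences for other groups. Recall that the Samuel compactification $S(G)$ of a discrete group $G$ is the space of ultrafilters on $G$, and that $q \in S(G)$ acts on every $G$-flow by $q \cdot x = \lim_{g \to q} g \cdot x$.

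\begin{cor}
  \label{c:groups}
  Let $G$ be a discrete abelian group with a subgroup that maps onto $\bF_p^\omega$. Then:
  \begin{enumerate}
  \item there is a set $D \sub G$ that meets every Bohr neighbourhood of $0$ and such that $\Cay(G, D)$ has a proper colouring with $4p^4$ colours;
  \item there is a syndetic set $A \sub G$ such that $A - A$ is not a Bohr neighbourhood of $0$;
  \item there is an element of $S(G)$ that acts trivially on the Bohr compactification of $G$ but has no fixed point in $M(G)$.
  \end{enumerate}
\end{cor}
\begin{proof}
  (i). In the notation of the previous proof, $D' = \bigcup_k D_k$ meets every subgroup of finite index in $\bF_p^\omega$, and $g \mapsto \sum_k (c_k(g_k) - c_k(0))$ is a proper colouring of its Cayley graph. Let $H \leq G$, let $\pi \colon H \to \bF_p^\omega$ be a surjective homomorphism, and put $D = \pi^{-1}(D')$. Pulling the colouring back to $H$ and copying it to each coset of $H$ gives a proper colouring of $\Cay(G, D)$.

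  Let $\varphi \colon G \to \bT^d$ be a homomorphism and let $F$ be the closure of $\varphi(\ker \pi)$. The induced homomorphism $\bF_p^\omega \to \bT^d/F$ has finite image, because a torus has finitely many elements of order $p$. So its kernel meets $D'$, that is, $\varphi(g) \in F$ for some $g \in D$. Then $0$ is in the closure of $\varphi(g + \ker \pi)$, and $g + \ker \pi \sub D$.

  (ii). The proper colourings of $\Cay(G, D)$ with $4p^4$ given colours form a non-empty $G$-flow under translation. Let $X$ be a minimal subflow and let $x \in X$. The set $A = \{g : x(g) = x(0)\}$ is syndetic by minimality, and $A - A$ is disjoint from $D$.

  (iii). Take an ultrafilter $q$ that contains $D$ and all Bohr neighbourhoods of $0$. It acts trivially on the Bohr compactification. For every $x \in X$, we have $(q \cdot x)(0) = \lim_{g \to q} x(g) \neq x(0)$. Thus $q$ has no fixed point in $X$, and hence none in $M(G)$.
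\end{proof}

Corollary~\ref{c:groups} applies, for a suitable $p$, to every infinite abelian group of bounded exponent, and to every abelian group of infinite torsion-free rank, such as the multiplicative group of the rationals.

\begin{rmk}
  In matroid theory, the least codimension of a subspace that avoids $D$ is called the \emph{critical number} of $D$. If it is equal to $\kappa$, the quotient map is a proper colouring of $\Cay(W, D)$ with $p^\kappa$ colours. Theorem~\ref{t:main2} says that no inequality holds in the other direction: the critical number is not bounded by any function of the chromatic number.
\end{rmk}

\begin{rmk}
  We have not tried to minimize the number of colours. By a theorem of Payan~\cite{Payan}, a Cayley graph of $\bF_2^n$ that has a proper colouring with three colours is bipartite, and its generating set then avoids a hyperplane. So for $p = 2$, the least number of colours for which Theorem~\ref{t:main2} holds lies between $4$ and $64$.
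\end{rmk}

\begin{thebibliography}{99}

\bibitem{AlonSpencer}
N.~Alon and J.~H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{Alweiss}
R.~Alweiss, \emph{New obstacles to multiple recurrence}, preprint, 2025.

\bibitem{Beck}
J.~Beck, \emph{An algorithmic approach to the Lov\'asz local lemma. I}, Random Structures Algorithms \textbf{2} (1991), 343--365.

\bibitem{BMT}
I.~Ben~Yaacov, J.~Melleray, and T.~Tsankov, \emph{Metrizable universal minimal flows of Polish groups have a comeagre orbit}, Geom. Funct. Anal. \textbf{27} (2017), 67--77.

\bibitem{Erdos}
P.~Erd\H{o}s, \emph{Graph theory and probability}, Canad. J. Math. \textbf{11} (1959), 34--38.

\bibitem{Folner}
E.~F{\o}lner, \emph{Note on a generalization of a theorem of Bogolio\`uboff}, Math. Scand. \textbf{2} (1954), 224--226.

\bibitem{GaoJackson}
S.~Gao and S.~Jackson, \emph{Countable abelian group actions and hyperfinite equivalence relations}, Invent. Math. \textbf{201} (2015), 309--383.

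\bibitem{Glasner}
E.~Glasner, \emph{On minimal actions of Polish groups}, Topology Appl. \textbf{85} (1998), 119--125.

\bibitem{GKR}
D.~Glasscock, A.~Koutsogiannis, and F.~K. Richter, \emph{On Katznelson's question for skew-product systems}, Bull. Amer. Math. Soc. \textbf{59} (2022), 569--606.

\bibitem{Griesmer}
J.~T. Griesmer, \emph{Special cases and equivalent forms of Katznelson's problem on recurrence}, Monatsh. Math. \textbf{200} (2023), 63--79.

\bibitem{HSW}
A.~E. Holroyd, O.~Schramm, and D.~B. Wilson, \emph{Finitary coloring}, Ann. Probab. \textbf{45} (2017), 2867--2898.

\bibitem{HKM}
B.~Host, B.~Kra, and A.~Maass, \emph{Variations on topological recurrence}, Monatsh. Math. \textbf{179} (2016), 57--89.

\bibitem{Katznelson}
Y.~Katznelson, \emph{Chromatic numbers of Cayley graphs on $\bZ$ and recurrence}, Combinatorica \textbf{21} (2001), 211--219.

\bibitem{Kriz}
I.~K\v{r}\'{\i}\v{z}, \emph{Large independent sets in shift-invariant graphs: solution of Bergelson's problem}, Graphs Combin. \textbf{3} (1987), 145--158.

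\bibitem{Lovasz}
L.~Lov\'asz, \emph{Kneser's conjecture, chromatic number, and homotopy}, J. Combin. Theory Ser. A \textbf{25} (1978), 319--324.

\bibitem{MPX}
G.~L. Miller, R.~Peng, and S.~C. Xu, \emph{Parallel graph decompositions using random shifts}, Proceedings of the 25th ACM Symposium on Parallelism in Algorithms and Architectures, 2013, 196--203.

\bibitem{Payan}
C.~Payan, \emph{On the chromatic number of cube-like graphs}, Discrete Math. \textbf{103} (1992), 271--277.

\bibitem{Pestov}
V.~Pestov, \emph{Dynamics of infinite-dimensional groups}, University Lecture Series, vol.~40, American Mathematical Society, 2006.

\bibitem{Veech}
W.~A. Veech, \emph{The equicontinuous structure relation for minimal abelian transformation groups}, Amer. J. Math. \textbf{90} (1968), 723--732.

\end{thebibliography}

\end{document}
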